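# Non-Signaling Proofs with $k$ Provers Capture Parallel Time $n^{O(k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the power of one-round non-signaling proofs for every number of provers. For $2\le k\le \mathrm{poly}(n)$, a language has a $k$-prover non-signaling proof if and only if an alternating machine decides it in time $n^{O(k)}$ and polynomial space. The class is the same whether we require only a gap of $n^{-O(k)}$, or perfect completeness and soundness $2^{-k}$. In particular, $O(\log T/\log n)$ provers can verify deterministic time $T$, and this is optimal unless time $T$ can be simulated in space $T^{o(1)}$.

The upper bound is a new parallel algorithm for the non-signaling value. The matching proof system uses non-signaling honest provers. We also give a version with deterministic local honest provers, at a quadratic cost in the number of provers.

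## 1 Introduction

In a multi-prover interactive proof (MIP) [BGKW88], a polynomial-time verifier questions several provers who cannot communicate. If each prover acts locally, such proofs capture NEXP [BFL91]. Non-signaling provers obey a weaker restriction: the distribution of the answers of any set of provers may depend only on the questions sent to that set.

Soundness against such provers has two main applications. It allows an MIP to be compiled into a one-round delegation scheme with a single prover [KRR13, KRR14]. It also yields hardness of approximating linear programs in small space [KRReg16]. Classically two provers are as good as many, but these applications rely on a growing number of provers. This leads to the following question.

*Which languages have a non-signaling proof with $k$ provers?*

We write NS MIP for a one-round proof system of this kind.

### 1.1 Prior Work

Two provers capture PSPACE, by Ito, Kobayashi and Matsumoto [IKM09] and Ito [Ito10]. Polynomially many capture EXP, by Kalai, Raz and Rothblum [KRR14], who verify time $T$ with $\mathrm{polylog}(T)$ provers.

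The closest work to ours is that of Holden and Kalai [HK20], who ask about the range between these two ends. They simulate $k$ provers in space $\mathrm{poly}(n,2^{k^2})$, provided that both the completeness error and the soundness error are at most $2^{-Ck^2}$. No characterization was given for any intermediate $k$. The related question of how small the locality of a non-signaling PCP can be is studied in [CMS19, JKS20].

### 1.2 Our Results

Let $\mathrm{DEPTH}(D)$ be the class of languages decided by an alternating Turing machine in time $D(n)\cdot\mathrm{poly}(n)$ and space $\mathrm{poly}(n)$. Equivalently, these languages have uniform circuits of depth $D\cdot \mathrm{poly}(n)$ and size $2^{\mathrm{poly}(n)}$ [Ruz81]. By [CKS81], $\mathrm{DEPTH}(1)=\mathrm{PSPACE}$ and $\mathrm{DEPTH}(2^{\mathrm{poly}(n)})=\mathrm{EXP}$. In between,
$$\mathrm{DTIME}(D)\subseteq\mathrm{DEPTH}(D)\subseteq\mathrm{SPACE}(D\cdot\mathrm{poly}(n)).$$

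As in [Ito10], both completeness and soundness refer to non-signaling provers, unless we say otherwise. All parameters are computable in time $\mathrm{poly}(n)$. The constant in $n^{O(k)}$ may depend on the language.

**Theorem 1.1 (Main).** *Let $2\le k(n)\le\mathrm{poly}(n)$. The following are equivalent for a language $\mathcal L$.*

1. *$\mathcal L$ has a $k$-prover NS MIP whose completeness and soundness differ by at least $n^{-O(k)}$.*
2. *$\mathcal L$ has a $k$-prover NS MIP with completeness $1$ and soundness $2^{-k}$.*
3. *$\mathcal L\in\mathrm{DEPTH}(n^{O(k)})$.*

For $k=\omega(\log n)$, this also characterizes the proofs with negligible errors. The theorem combines the next two results.

**Theorem 1.2.** *If $\mathcal L$ has a $k$-prover NS MIP with gap $\epsilon\ge2^{-\mathrm{poly}(n)}$, then $\mathcal L\in\mathrm{DEPTH}(n^{O(k)}\epsilon^{-6})$.*

**Theorem 1.3.** *Let $1\le r,K\le\mathrm{poly}(n)$. Every language in $\mathrm{DEPTH}(n^{O(r)})$ has a $(K+1)$-prover NS MIP with completeness $1$ and soundness $(30r/K)^{K/2}$.*

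Let us derive Theorem 1.1. Clearly (2) implies (1), and (1) implies (3) by Theorem 1.2. Assume (3). On input lengths with $k>480$, apply Theorem 1.3 with $K=k-1$ and $r=\lfloor K/480\rfloor$. The soundness is at most $4^{-K}\le2^{-k}$. On the remaining lengths $\mathcal L$ is decidable in polynomial space, so it has a two-prover NS MIP with completeness $1$ and exponentially small soundness [IKM09].

**Corollary 1.4.** *Let $n^{\omega(1)}\le T\le2^{\mathrm{poly}(n)}$. Every language in $\mathrm{DTIME}(T)$ has an NS MIP with $k=O(\log T/\log n)$ provers, completeness $1$ and soundness $2^{-k}$. If $o(\log T/\log n)$ provers suffice, even with an inverse polynomial gap, then $\mathrm{DTIME}(T)\subseteq\mathrm{SPACE}(T^{o(1)})$.*

The honest provers in Theorem 1.3 are not local. For local honest provers we prove the following.

**Theorem 1.5.** *Let $1\le r,t\le\mathrm{poly}(n)$. Every language in $\mathrm{DEPTH}(n^{O(r)})$ has an NS MIP with $O(r^2)$ provers and soundness $1-\Omega(r^{-3})$, and one with $O(r^5t)$ provers and soundness $2^{-t}$. In both, deterministic local provers achieve completeness $1$.*

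Thus the characterization holds for local honest provers up to a polynomial change in $k$. For example, $\mathrm{polylog}(n)$ such provers with negligible soundness capture exactly $\mathrm{DEPTH}(2^{\mathrm{polylog}(n)})$. We do not know whether $O(r^2)$ can be improved to $O(r)$.

## 2 Our Techniques

A non-signaling strategy can be queried one prover at a time, with each question depending on the earlier answers. Both directions of Theorem 1.1 show that each of these $k$ adaptive steps is worth a factor of $\mathrm{poly}(n)$ in depth.

### 2.1 Overview of the proof of Theorem 1.2

We measure how far a vector is from being non-signaling by the total violation that an adaptive decision tree can collect. We show that violation $\delta$ in this norm can be repaired at cost $(4k)^k\delta$. The repair uses the inclusion–exclusion construction of [HK20], applied to the vector plus a correction proportional to its violation. The constraints can therefore be replaced by a penalty, as is done for a different problem in [GW13].

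Next we smooth the norm, in the spirit of the gradient-stable approximations of [KMS23], and use its gradient to price the constraints. The key fact concerns a bounded increasing sequence of vectors. However long the sequence is, the coordinatewise maximum of all its gradients has weight only $n^{O(k)}$ against any non-signaling strategy.

Our algorithm therefore keeps a cumulative record of its violations, which can only increase. It also keeps a budget for each variable. Budgets grow multiplicatively, as the variables do in positive linear programming [LN93, You01].

### 2.2 Overview of the proofs of Theorems 1.3 and 1.5

Someone who knows the true computation can find an error in a claimed computation of depth $n^r$ by $r$ rounds of $n$-ary search. This is how competing-prover protocols work [FK97, KR14]. Our verifier cannot run this search, but our soundness analysis can.

We secret-share the questions of the search, so that each prover's question remains uniformly random. By non-signaling, each prover then passes its test during the search exactly as often as in the real game.

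It remains to make the secret-shared answers of passing provers consistent. For this we evaluate the consistency predicate on shares [GMW87] and check the resulting views, as in [IKOS07]. One extra prover holds commitments of the type used in [BGKW88]. These are binding between two other provers, much as in the three-prover scheme of [FF15].

For local honest provers, we instead hide the search on random lines [BF90] and use the grid argument from low-degree testing [RS96].

## 3 Preliminaries

A verifier and an input $x\in\{0,1\}^n$ define a game with question sets $Q_1,\dots,Q_k$ and answer sets $A_1,\dots,A_k$, each of size at most $2^{\mathrm{poly}(n)}$. The verifier uses fair private coins.

**Definition 3.1.** A *strategy* assigns a distribution $p_q$ on $\prod_iA_i$ to every $q\in\prod_iQ_i$. It is *non-signaling* if, for every $S\subseteq[k]$, the distribution of $a_S$ depends only on $q_S$. The value $\mathcal V_{\mathrm{NS}}$ of the game is the largest acceptance probability of a non-signaling strategy. An NS MIP for $\mathcal L$ has *completeness* $c$, *soundness* $s$ and *gap* $c-s$ if $\mathcal V_{\mathrm{NS}}\ge c$ for $x\in\mathcal L$ and $\mathcal V_{\mathrm{NS}}\le s$ for $x\notin\mathcal L$.

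Questions can be changed one at a time. So a strategy is non-signaling as soon as no prover's question affects the joint distribution of the other provers' answers.

**Notation.** A *node* is a partial transcript $v=(S,q_S,a_S)$, and $|v|=|S|$. The *root* $\emptyset$ has $S=\emptyset$, and $v$ is *full* if $|v|=k$. A *move at $v$* is a triple $m=(v,i,q_i)$ with $i\notin S$. Its *children*, $\mathrm{ch}(m)$, are the $|A_i|$ nodes that extend $v$ by $q_i$ and an answer to it.

A non-signaling strategy gives each node a marginal probability $p(v)$. We can query it adaptively: after the move $m$ at $v$, the child $u$ occurs with probability $p(u)/p(v)$. An *experiment* is a procedure with coins $\omega$ that queries every prover once in this way.

**Lemma 3.2.** *Consider an experiment on a non-signaling strategy.*

1. *If the questions to a set $S$ depend only on $\omega$, then given $\omega$, the answers $a_S$ have probability $p(S,q_S,a_S)$.*
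2. *Suppose the question tuple is always one of $q^1(\omega),\dots,q^Z(\omega)$. Then the probability of any event determined by $(\omega,q,a)$ is at most the sum of its probabilities in the $Z$ non-adaptive experiments that ask $q^1(\omega),\dots,q^Z(\omega)$ respectively.*

*Proof.* Fix $\omega$. By telescoping, a full transcript $(q,a)$ has probability $p_q(a)$ if it is consistent with the procedure, and $0$ otherwise. This gives (2). For (1), query $S$ first and then simulate the procedure using the stored answers. The consistent transcripts are the same, so the distribution is the same. ∎

## 4 Non-Signaling Proofs with $k$ Provers are in $\mathrm{DEPTH}(n^{O(k)})$

In this section we prove Theorem 1.2. Fix the game, and an integer $L=\mathrm{poly}(n)$ with $L\ge\max(k,2)$ such that there are at most $2^L$ nodes and at most $2^L$ moves. Inequalities, products, maxima and absolute values of vectors are coordinatewise.

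For a full node $v=([k],q,a)$, let $V_v$ be the probability over the verifier's coins that it asks $q$ and would accept $a$. Put $V_v=0$ at other nodes. A non-signaling strategy $p$ is then accepted with probability $\langle V,p\rangle$.

For a vector $f$ on nodes and a move $m$ at $v$, define
$$(Gf)_m=f_v-\sum_{u\in\mathrm{ch}(m)}f_u,\qquad (Hf)_m=f_v+\sum_{u\in\mathrm{ch}(m)}f_u .$$
A non-signaling strategy satisfies $Gp=0$ and $(Hp)_m=2p(v)$.

For a vector $e$ on moves, put $d_v=0$ at full nodes, and
$$d_v=\max_{m\text{ at }v}\Big(|e_m|+\sum_{u\in\mathrm{ch}(m)}d_u\Big),\qquad \|e\|=d_\emptyset .$$
Thus $\|e\|$ is the largest sum of $|e_m|$ over the moves of a decision tree. In particular $\max_m|e_m|\le\|e\|\le\sum_m|e_m|$.

### 4.1 Repairing an Almost Non-Signaling Vector

**Lemma 4.1.** *Every $f\ge0$ satisfies $\langle V,f\rangle\le\mathcal V_{\mathrm{NS}}\cdot\big(f_\emptyset+(4k)^k\|Gf\|\big)$.*

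*Proof.* Define $d$ from $e=Gf$, and let $\mu_v=f_v+(4k)^{k-|v|}d_v$.

Fix $q$. For $v=(S,q_S,a_S)$ and $T\supseteq S$, let $f^T(v)$ be the sum of $f$ over the nodes $(T,q_T,a_T)$ that extend $v$. Define $d^T(v)$ and $\mu^T(v)$ in the same way. We claim that
$$|f^T(v)-f_v|+d^T(v)\le d_v.\tag{1}$$
This is trivial for $T=S$. Otherwise pick $i\in T\setminus S$ and let $m=(v,i,q_i)$. The left side is at most
$$|e_m|+\sum_{u\in\mathrm{ch}(m)}\big(|f^T(u)-f_u|+d^T(u)\big).$$
By induction on $|T\setminus S|$, this is at most $|e_m|+\sum_u d_u\le d_v$.

Add a symbol $*$ to each answer set. For the tuple that equals $a_S$ on $S$ and $*$ elsewhere, put
$$\nu_q(a_S,*)=\sum_{T\supseteq S}(-1)^{|T\setminus S|}\mu^T(v).$$
If $v$ is full, this equals $f_v\ge 0$. Otherwise let $j=k-|S|\ge1$. The signs sum to zero, so (1) gives
$$\nu_q(a_S,*)\ge\Big((4k)^j-2^j-\sum_{l=1}^j\binom jl(4k)^{j-l}\Big)d_v\ge(4k)^j\Big(1-\frac12-\frac13\Big)d_v\ge0 .$$

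By Möbius inversion, the event that the provers in $S$ answer $a_S$ has $\nu_q$-mass $\mu_v$, which depends only on $q_S$. Marginals that involve $*$ are determined from these by inclusion–exclusion, so they too depend only on $q_S$. The total mass is $\mu_\emptyset$.

If $\mu_\emptyset=0$, then $\langle V,f\rangle=0$. Otherwise $\nu/\mu_\emptyset$ is a non-signaling strategy. It remains so when each prover replaces $*$ by a fixed answer, and it is then accepted with probability at least $\langle V,f\rangle/\mu_\emptyset$. ∎

### 4.2 Smoothing the Norm

For $e>0$, put $N_v=0$ at full nodes, and
$$N_m=e_m+\sum_{u\in\mathrm{ch}(m)}N_u,\qquad N_v=\Big(\sum_{m\text{ at }v}N_m^L\Big)^{1/L},\qquad N(e)=N_\emptyset .$$
The function $N$ is convex, increasing, differentiable and homogeneous of degree one. An $\ell_L$ norm of at most $2^L$ numbers is at most twice their maximum, so $\|e\|\le N(e)\le2^k\|e\|$.

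**Lemma 4.2.**

1. *If $e\le e'\le(1+\frac1{kL})e$, then $N(e')-N(e)\le3\langle\nabla N(e),e'-e\rangle$.*
2. *If $0<e^0\le e^1\le\dots\le e^T\le2^{4L}e^0$, then every non-signaling strategy $p$ satisfies*
$$\big\langle\max_t\nabla N(e^t),\,Hp\big\rangle\le(60L^2)^k .$$

*Proof.* For a move $m$ at $v$, let $\theta_m=\partial N_v/\partial N_m=(N_m/N_v)^{L-1}$. By the chain rule, $\nabla_mN$ is the sum of $\theta_{m_1}\cdots\theta_{m_j}$ over all paths of moves $m_1,\dots,m_j=m$ from the root. Here $j\le k$.

(1) Passing from $e$ to $e'$ multiplies each $\theta_m$ by at most $(1+\frac1{kL})^L$. Hence $\nabla N(e')\le3\nabla N(e)$. By convexity, $N(e')-N(e)\le\langle\nabla N(e'),e'-e\rangle$.

(2) Fix a node $v$ that is not full. Hölder's inequality gives $\sum_{m\text{ at }v}\theta_m\le(2^L)^{1/L}=2$. Group the times $t$ by the value of
$$\big\lfloor L\log_2\big(N_v(e^t)/N_v(e^0)\big)\big\rfloor .$$
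There are at most $4L^2+1\le5L^2$ groups. Let $t'$ be the last time in the group of $t$. Then $N_m(e^t)\le N_m(e^{t'})$ and $N_v(e^t)\ge2^{-1/L}N_v(e^{t'})$, so $\theta_m(e^t)\le2\theta_m(e^{t'})$. Writing $\bar\theta_m=\max_t\theta_m(e^t)$, we obtain
$$\sum_{m\text{ at }v}\bar\theta_m\le20L^2 .$$

Now put $E_v=0$ at full nodes, and
$$E_v=\sum_{m\text{ at }v}\bar\theta_m\Big(2p(v)+\sum_{u\in\mathrm{ch}(m)}E_u\Big).$$
By the path formula, the quantity we want to bound is at most $E_\emptyset$. Since $\sum_{u\in\mathrm{ch}(m)}p(u)=p(v)$, induction gives $E_v\le(60L^2)^{k-|v|}p(v)$. ∎

### 4.3 The Algorithm

Let $s$ be the soundness, and let $\kappa$ be the least power of two that is at least $(4k)^k$. Put
$$w=\frac{V-s\mathbf 1_\emptyset}{2\kappa},\qquad\delta=\frac{\epsilon}{2\kappa}.$$
By Lemma 4.1, it suffices to distinguish two cases.

- **Yes:** some non-signaling strategy $p$ has $\langle w,p\rangle\ge\delta$. Note also that $\langle|w|,p\rangle\le1$.
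- **No:** every $f\ge0$ has $\langle w,f\rangle\le\frac12\|Gf\|$.

We first solve the problem with fixed prices $y$ and fixed budgets $b$, by online gradient descent [Zin03].

**Lemma 4.3.** *Let $y>0$ be a vector on moves, $b>0$ a vector on nodes, and $\eta\le1$ a power of two. In $\eta^{-2}$ steps one can compute $f$ with $0\le f\le b$, and $z$ with $|z|\le1$, such that $g=\max(0,\,w-G^\top(yz))$ satisfies*
$$\langle y,|Gf|\rangle+\langle g,b\rangle\le\langle w,f\rangle+2\eta\langle y,Hb\rangle .$$

*Proof.* Let $I=\eta^{-2}$, and obtain $h$ by rounding each coordinate of $Hb$ up to a power of two. Start with $z^1=0$.

In step $j$, let $f^j$ equal $b$ where $w-G^\top(yz^j)$ is positive, and $0$ elsewhere. Let $a^j=Gf^j/h$, so that $|a^j|\le1$. Let $z^{j+1}$ be $z^j+\eta a^j$ clipped to $[-1,1]$. Output the averages $f$ and $z$ over $j\le I$.

For every move $m$ and every $\zeta\in[-1,1]$,
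$$(z^{j+1}_m-\zeta)^2\le(z^j_m-\zeta)^2-2\eta a^j_m(\zeta-z^j_m)+\eta^2 .$$
Summing over $j$ gives $\frac1I\sum_ja^j_m(\zeta-z^j_m)\le\eta$. Take $\zeta$ to be the sign of $(Gf)_m$, multiply by $y_mh_m$, and sum over $m$. This yields
$$\langle w,f\rangle-\langle y,|Gf|\rangle+\eta\langle y,h\rangle\ge\frac1I\sum_j\big\langle w-G^\top(yz^j),f^j\big\rangle .$$
The $j$-th term on the right equals $\langle\max(0,w-G^\top(yz^j)),b\rangle$. By convexity, the average is at least $\langle g,b\rangle$. Finally, $h\le 2Hb$. ∎

**Parameters.** Let $M=2kL$ and $Y=12(60L^2)^k$. Choose, in this order,
$$\beta\le\frac{\delta}{2Y},\qquad\gamma\le\frac\beta M,\qquad T>\frac{16LY}{\gamma\delta},\qquad\eta\le\frac1{96T},$$
each being the power of two nearest to its bound that satisfies it. Then $T=L^{O(k)}\epsilon^{-2}$.

**The algorithm.** Start with $b^0=\mathbf 1$ and $e^0=MHb^0$. For $t=0,\dots,T-1$:

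1. Compute a vector $y^t$ of powers of two with $3\nabla N(e^t)\le y^t\le12\nabla N(e^t)$.
2. Apply Lemma 4.3 to $y^t$ and $b^t$, obtaining $f^t,z^t,g^t$.
3. Let $J_t=\{v: g^t_v\ge\beta(H^\top y^t)_v\}$. Obtain $b^{t+1}$ from $b^t$ by multiplying the coordinates in $J_t$ by $1+\gamma$.
4. Set $e^{t+1}=e^t+|Gf^t|+MH(b^{t+1}-b^t)$. If some coordinate exceeds $2^{4L}M$, stop and accept.

If all rounds end without accepting, reject.

By induction $e^t\ge MHb^t$. Since $|Gf^t|\le Hb^t$, it follows that
$$e^t\le e^{t+1}\le\Big(1+\frac1M+\gamma\Big)e^t\le\Big(1+\frac1{kL}\Big)e^t .$$

**Claim 4.4.** *In the No case the algorithm rejects.*

*Proof.* By the definition of $J_t$,
$$M\langle H^\top y^t,b^{t+1}-b^t\rangle\le\frac{M\gamma}{\beta}\langle g^t,b^t\rangle\le\langle g^t,b^t\rangle .$$
By homogeneity, $\langle y^t,Hb^t\rangle\le12\langle\nabla N(e^t),e^t\rangle=12N(e^t)$. Lemmas 4.2(1) and 4.3 now give
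$$N(e^{t+1})-N(e^t)\le\langle y^t,|Gf^t|\rangle+\langle g^t,b^t\rangle\le\langle w,f^t\rangle+24\eta N(e^t).$$

Sum this over the first $t$ rounds, and let $F=\sum_{j<t}f^j$. Since $|GF|\le e^t$, the No case gives $\langle w,F\rangle\le\frac12N(e^t)$. Therefore
$$N(e^t)\le N(e^0)+\tfrac12N(e^t)+\tfrac14N(e^t).$$
So every coordinate of $e^t$ is at most $4N(e^0)\le4\cdot2^k\cdot2^{2L}M\le2^{4L}M$. ∎

**Claim 4.5.** *In the Yes case the algorithm accepts.*

*Proof.* Suppose it rejects. Then $e^T\le2^{4L}e^0$. By Lemma 4.2(2), the vector $\bar y=\max_ty^t$ satisfies $\langle\bar y,Hp\rangle\le Y$.

Also $b^T\le2^{4L}\mathbf 1$, because $MHb^T\le e^T$. Since $\log_2(1+\gamma)\ge\gamma$, each node lies in at most $4L/\gamma$ of the sets $J_t$.

Using $Gp=0$ and $g^t\le|w|+H^\top\bar y$, we have in every round
$$\delta\le\big\langle w-G^\top(y^tz^t),p\big\rangle\le\langle g^t,p\rangle\le\beta Y+\sum_{v\in J_t}\big(|w|+H^\top\bar y\big)_v\,p(v).$$
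Summing over $t$ gives $\delta T/2\le(4L/\gamma)(1+Y)\le8LY/\gamma$. This contradicts the choice of $T$. ∎

**Proof of Theorem 1.2.** It remains to implement the algorithm. It takes $O(T\eta^{-2})=n^{O(k)}\epsilon^{-6}$ steps, counting those of Lemma 4.3. Its state consists of $2^{\mathrm{poly}(n)}$ dyadic rationals, each of $\mathrm{poly}(n,T)\le2^{\mathrm{poly}(n)}$ bits.

The vector $V$ is computed by enumerating the verifier's coins. To compute $y^t$, we use $O(k)$ layers of sums, products, quotients and roots of positive numbers, each to relative error $2^{-\mathrm{poly}(L)}$. Every other step uses a constant number of layers of sums, products and comparisons. Hence each bit of the next state is computable in space $\mathrm{poly}(n)$, given oracle access to the current state.

An alternating machine verifies such a computation in time $\mathrm{poly}(n)$ by repeated halving [CKS81]. It ends at a single transition, and thus with at most one claim about a bit of the earlier state. It then reuses its space to verify that claim in the same way. The total time is $n^{O(k)}\epsilon^{-6}$, and the space is $\mathrm{poly}(n)$. ∎

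## 5 The Proof of Theorem 1.3

Fix $\mathcal L\in\mathrm{DEPTH}(n^{O(r)})$ and an input $x$. We work over $\mathbb F=\mathrm{GF}(2^\lambda)$, where $\lambda$ is a sufficiently large polynomial in $n$. Bits and small integers are identified with field elements through their binary expansions. Let $\mathbb F'$ be the half of $\mathbb F$ whose top bit is $1$. It contains none of these small integers.

### 5.1 Finding an Error with $r+1$ Adaptive Questions

We start with a standard arithmetization (compare [She92, TV07]).

**Lemma 5.1.** *There are $m,J,B,\Delta\le\mathrm{poly}(n)$, independent of $\lambda$, and polynomials $g_0,\dots,g_D:\mathbb F^m\to\mathbb F$ of degree at most $\Delta/J$, where $D=B^r$, with the following properties.*

1. *$g_0\equiv0$. Also $g_D\equiv1$ if $x\in\mathcal L$, and $g_D\equiv0$ otherwise.*
2. *For all $t\ge1$ and $u\in\mathbb F^m$,*
$$g_t(u)=\Phi_t\big(u,\,g_{t-1}(\alpha_1(u)),\dots,g_{t-1}(\alpha_J(u))\big),$$
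*where $\Phi_t$ and the maps $\alpha_l$ are computable in polynomial time from $x$, their indices and their arguments.*

*Proof.* Encode configurations of the alternating machine by $m$ bits, and give each configuration two successors. The bits of the successors and the type of a configuration are computed by uniform formulas of polynomial size. Arithmetize these formulas. This gives successor maps $s_0,s_1$ and indicators $\chi_{\rm acc},\chi_\forall,\chi_\exists$, all of degree $\mathrm{poly}(n)$.

A *phase* first replaces the current polynomial $g$ by
$$\chi_{\rm acc}+\chi_\forall\, ab+\chi_\exists\,(a+b-ab),\qquad\text{where }a=g\circ s_0,\ \ b=g\circ s_1 .$$
Then, for $i=1,\dots,m$, it replaces $g$ by $(1-u_i)\,g|_{u_i=0}+u_i\,g|_{u_i=1}$. Each phase ends with a multilinear polynomial, so all degrees stay $\mathrm{poly}(n)$.

Start from $g_0\equiv0$. After $j$ phases, the value at a configuration indicates whether it has an accepting subtree of height less than $j$. After $n^{O(r)}$ phases, replace $g$ by its value at the initial configuration. Finally, pad with identity steps to length $B^r$, for a suitable $B=\mathrm{poly}(n)$. The maps $\alpha_l$ are $s_0,s_1$, the $2m$ substitutions, one constant map, and the identity. ∎

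We define two kinds of *virtual questions*. Their answers are read as lists of univariate polynomials of degree at most $\Delta$.

- A *search question* is $(j,t,\ell,\tau)$. Here $j\in[r]$, $t<D$ is a multiple of $B^{r-j+1}$, $\ell:\mathbb F\to\mathbb F^m$ is affine, and $\tau\in\mathbb F$. Its correct answer is $(y_0,\dots,y_B)$ with $y_i=g_{t+iB^{r-j}}\circ\ell$.
- A *final question* is $(r+1,t,\gamma,\sigma)$. Here $t<D$, $\gamma:\mathbb F\to\mathbb F^m$ is a curve of degree at most $J$, and $\sigma\in\mathbb F$. Its correct answer is $g_t\circ\gamma$.

Call $\rho=(\ell,\tau,\gamma,\sigma)$ *linked* if $\gamma(\tau)=\ell(0)$ and $\gamma(l)=\alpha_l(\ell(\sigma))$ for all $l\in[J]$.

The polynomial-time predicate $\Psi(w,y,w',y')$ takes two questions with their answers. It accepts unless one of the following conditions is violated, where $0\le i<B$.

- **(a)** If $w=(1,0,\ell,\tau)$, then $y_0\equiv0$ and $y_B\equiv1$.
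- **(b)** If $w=(j,t,\ell,\tau)$ with $j<r$, and $w'=(j+1,t+iB^{r-j},\ell,\tau)$, then $y'_0=y_i$ and $y'_B=y_{i+1}$.
- **(c)** If $w=(r,t,\ell,\tau)$, $w'=(r+1,t+i,\gamma,\sigma)$, and $(\ell,\tau,\gamma,\sigma)$ is linked, then
$$y'(\tau)=y_i(0)\quad\text{and}\quad y_{i+1}(\sigma)=\Phi_{t+i+1}\big(\ell(\sigma),y'(1),\dots,y'(J)\big).$$

Questions and answers are encoded as bit strings of fixed lengths, and a malformed question has the all-zero string as its correct answer. If $x\in\mathcal L$, then $\Psi$ accepts every two questions with their correct answers.

**The guide.** The guide is an inefficient procedure used only in the analysis. It picks a uniform $\ell$ and uniform $\sigma,\tau\in\mathbb F'$, all independent. It lets $\gamma$ be the unique curve that makes $\rho$ linked. Its first question is $(1,0,\ell,\tau)$.

Given an answer $y$ to $(j,t,\ell,\tau)$, it picks the least $i_j$ such that $y_{i_j}$ is correct and $y_{i_j+1}$ is not. If there is none, it takes $i_j=0$. Its next question is $(j+1,t+i_jB^{r-j},\ell,\tau)$ if $j<r$, and $(r+1,t+i_r,\gamma,\sigma)$ if $j=r$. Each of its questions is thus determined by $\rho$ and a *label* $(j,t)$.

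An answer is *lucky* if it contains an incorrect polynomial that agrees with the correct one at the *hidden point*. The hidden point is $\sigma$ for a search question and $\tau$ for a final question.

**Lemma 5.2.**

1. *If $x\notin\mathcal L$ and $\Psi$ accepts every two consecutive questions of the guide with their answers, then one of the $r+1$ answers is lucky.*
2. *Fix a label. Conditioned on the question with that label, any fixed answer is lucky with probability at most $\xi=2(B+1)\Delta/|\mathbb F|$ over $\rho$.*

*Proof.* (1) By (a), the first answer starts with a correct polynomial and ends with an incorrect one. By (b), so does every search answer. Hence in the $r$-th answer, $y_{i_r}$ is correct and $y_{i_r+1}$ is not.

By the first equation of (c), the final answer $y'$ is correct at $\tau$. So it is either lucky or correct. If it is correct, the second equation shows that $y_{i_r+1}$ is correct at $\sigma$, and the $r$-th answer is lucky.

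(2) It suffices to show that the hidden point is independent of the question. This is clear for search questions. For a final question, fix $\sigma$, $\tau$ and $\ell(\sigma)$. The point $\ell(0)$ is still uniform. So $\gamma$ is uniform among the curves of degree at most $J$ with $\gamma(l)=\alpha_l(\ell(\sigma))$ for $l\in[J]$. This distribution does not depend on $\tau$. ∎

### 5.2 The Proof System

We may assume $K\ge30r$. There are $K$ *workers*, numbered $1,\dots,K$, and one further prover $P_0$. All sums below are in characteristic two.

The verifier sends $P_0$ a uniform $z\in\mathbb F$. It sends worker $i$ uniform strings $w_{ij}$, one for each $j\ne i$. All questions are independent. Worker $i$ answers with strings $y_{ij}$ and the data described next. We say that the pair $\{i,j\}$ *holds* the virtual question $w_{ij}+w_{ji}$ and the virtual answer $y_{ij}+y_{ji}$.

Fix a circuit for $\Psi$ made of XOR gates, AND gates and constants. For every ordered choice of two disjoint pairs, the four workers evaluate this circuit on what the two pairs hold. Each of them has a one-bit *share* of each wire, determined by its own question and answer.

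- **Inputs.** A worker's share of an input of its own pair $\{i,j\}$ is its bit of $w_{ij}$ or $y_{ij}$. Its share of an input of the other pair is $0$. Constants are given to one fixed worker, and the others have share $0$.
- **XOR gates.** Each worker adds its two shares.
- **AND gates.** Let $a_i,b_i$ be worker $i$'s shares of the two inputs. There is a *transfer* from each of the four workers $i$ to each other one $j$. The sender $i$ reports a bit $\mu$ and $u_0,u_1\in\mathbb F$. The receiver $j$ reports a bit $\nu$ and $u\in\mathbb F$. The prover $P_0$ reports $h_0,h_1\in\mathbb F$. The checks are
$$\text{sender: }\ h_c=(\mu+ca_i)z+u_c\ \text{ for }c=0,1;\qquad\text{receiver: }\ h_{b_j}=\nu z+u .$$
Worker $i$'s share of the gate's output is $a_ib_i$ plus all the bits $\mu$ and $\nu$ that it reports at this gate.
- **Output.** $P_0$ reports one bit for each of the four workers. A worker's check is that these bits sum to $1$, and that its bit equals its share of the output wire.

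A worker *passes* if all its checks hold, and the verifier accepts if all workers pass. Whether a worker passes depends only on its own question and answer and those of $P_0$.

Call a transfer *correct* if $\nu=\mu+a_ib_j$. If all transfers in an evaluation are correct, then the shares of every wire sum to its true value. Call a transfer *broken* if $z=u+u_{b_j}$. A transfer whose checks both hold is correct or broken. We conclude:

> $(*)$ If the four workers of an evaluation pass and no transfer is broken, then $\Psi$ accepts what the two pairs hold.

**Claim 5.3.** *If $x\in\mathcal L$, then some non-signaling strategy is always accepted.*

*Proof.* For each pair, let $y_{ij},y_{ji}$ be uniform subject to summing to the correct answer. In each transfer, choose $\mu,u_0,u_1$ uniformly, set $\nu=\mu+a_ib_j$ and $u=u_{b_j}$, and define $h_0,h_1$ by the sender's check. Let $P_0$ report the true output shares. Every check holds.

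The workers' answers do not depend on $z$. Now fix a worker $i$. We sample all the other answers without using its question.

The strings $y_{ji}$ are uniform. Pairs and evaluations that do not involve $i$ are sampled as above. An evaluation involving $i$ is sampled gate by gate. In a transfer whose sender is not $i$, the data reported by provers other than $i$ depend only on their own shares and fresh coins. In a transfer from $i$ to $j$, the triple $(\nu,u,h_{1-b_j})$ is uniform given everything earlier, because $(\mu,u_0,u_1)$ is. We then set $h_{b_j}=\nu z+u$. Finally, the output bit for $i$ is $1$ plus the other three. ∎

### 5.3 Soundness

Let $x\notin\mathcal L$ and fix a non-signaling strategy. For $C\subseteq[K]$, let $P(C)$ be the probability that all workers in $C$ pass in the real game. Put $\epsilon_0=K^{-K/2-1}$.

**Claim 5.4.** *If $M=K-|C|\ge1$, then some $i\notin C$ satisfies $P(C\cup\{i\})\le3\sqrt{r/M}\cdot P(C)+\epsilon_0$.*

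*Proof.* Let $g=\lceil\sqrt{M/r}\,\rceil$. Split the workers outside $C$ into $\lceil M/g\rceil$ *blocks* of size at most $g$.

Consider the following experiment. Start the guide, and query $P_0$ and $C$ with uniform questions. Then query the blocks in order. Each pair inside the current block receives a fresh uniform sharing of the guide's current question. All other strings $w_{ij}$ are uniform.

A block *succeeds* if at least two of its workers pass. In that case, the answer held by its first two passing workers is given to the guide, which moves to its next question. Once the guide has reached its final question, it keeps repeating it.

*The experiment preserves each passing probability.* Fix $i\notin C$. A fresh sharing of $w$ can be generated by choosing $w_{ij}$ at the very start and later setting $w_{ji}=w+w_{ij}$. Then the questions to $P_0$, $C$ and $i$ depend only on the coins, and they are uniform and independent. By Lemma 3.2(1), all of $C\cup\{i\}$ pass with probability $P(C\cup\{i\})$. Likewise, all of $C$ pass with probability $P(C)$. So if $W$ is the number of passing workers outside $C$, then
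$$\sum_{i\notin C}P(C\cup\{i\})=\mathbb E\big[W\cdot\mathbf 1[\text{all of }C\text{ pass}]\big].\tag{2}$$

*Bad events are rare.* Call the outcome *bad* if some transfer is broken, or if some pair inside a block holds a lucky answer. There are at most $((r+1)D)^K$ ways to assign labels to the blocks. Fix one, and consider the resulting non-adaptive experiment.

The workers' questions are independent of $z$. By non-signaling, so is their whole transcript. Thus each transfer is broken with probability $1/|\mathbb F|$.

The questions of two workers in one block depend on $\rho$ only through that block's virtual question. By non-signaling, the same holds for their answers. By Lemma 5.2(2), they hold a lucky answer with probability at most $\xi$.

Lemma 3.2(2) now bounds the probability of a bad outcome in the adaptive experiment by
$$((r+1)D)^K\cdot\mathrm{poly}(n,\lambda)\cdot2^{-\lambda}.$$
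This is at most $\epsilon_0$ when $\lambda$ is a large enough polynomial.

*Few workers pass.* Suppose the outcome is not bad. If $r+1$ blocks succeeded, then $(*)$ and Lemma 5.2(1) would give a lucky answer. So at most $r$ blocks succeed, and
$$W\le\lceil M/g\rceil+r(g-1)\le3\sqrt{rM}.$$
The right side of (2) is therefore at most $3\sqrt{rM}\,P(C)+M\epsilon_0$. Averaging over the $M$ choices of $i$ proves the claim. ∎

**Proof of Theorem 1.3.** Completeness is Claim 5.3. For soundness, start from $C=\emptyset$ and apply Claim 5.4 $K$ times. Since $P(C\cup\{i\})\le P(C)$, each factor $3\sqrt{r/M}$ may be replaced by its minimum with $1$, so the additive errors do not grow. Hence
$$P([K])\le\frac{(9r)^{K/2}}{\sqrt{K!}}+K\epsilon_0\le\Big(\frac{25r}K\Big)^{K/2}+K^{-K/2}\le\Big(\frac{30r}K\Big)^{K/2}.\qquad∎$$

## 6 The Proof of Theorem 1.5

We keep the notation of Section 5.1. Put $\rho_j=(\ell,\tau)$ for $j\le r$, $\rho_{r+1}=(\gamma,\sigma)$, and $\rho_{r+2}=\rho$. The guide's $j$-th question is determined by $\rho_j$ and its choices $i_1,\dots,i_{j-1}$. We encode the choice $i_l$ by the corresponding unit vector $X_l\in\mathbb F^B$, and call the resulting tuples $X=(X_1,\dots,X_r)$ *valid*.

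**Polynomial identities.** Let $y^1,\dots,y^{r+1}$ denote the virtual answers, as bit strings. Consider the circuit that, given $\rho$, $X$ and these answers, checks $\Psi$ on all consecutive pairs. Let $y^{r+2}$ denote its wire values. There is an efficiently computable system of quadratic equations $E_\rho(X,y)=0$ over $\mathbb F$ stating that all $y^j$ are Boolean and that $y^{r+2}$ is an accepting computation.

Suppose $x\in\mathcal L$. Extend the correct value of $y^j$ from valid tuples to all $X$ by
$$Y^j(X)=\sum_{i_1,\dots,i_{j'}}X_{1,i_1}\cdots X_{j',i_{j'}}\;y^j(\rho_j,i_1,\dots,i_{j'}),\qquad j'=\min(j-1,r).$$
Then $E_\rho(X,Y(X))$ has degree at most $2r$ and vanishes on valid tuples.

Let $Z(X)$ list the polynomials $1-\sum_iX_{l,i}$, $\ X_{l,i}^2-X_{l,i}$, and $X_{l,i}X_{l,i'}$ for $i\ne i'$. These vanish on valid tuples. Use them to eliminate each $X_{l,0}$, and then all squares and products within each $X_l$. This never raises the degree. The monomials that remain are linearly independent on the valid tuples, so the remainder is zero. Hence
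$$E_\rho(X,Y(X))=h(X)\,Z(X)\quad\text{for all }X,\tag{3}$$
where $h$ is a matrix of polynomials of degree at most $2r$ that depends on $\rho$. We append $h$ to $Y^{r+2}$.

**The proof system.** Let $R=4r+1$. For each level $j\in[r+2]$ there are $R$ *row provers* and $R$ *column provers*. Each receives $\rho_j$ and a line (an affine map from $\mathbb F$) in the variables $X_1,\dots,X_{j'}$. It returns a vector of univariate polynomials of degree at most $2r$. The honest answer is the restriction of $Y^j$ to the line.

The verifier samples $\rho$ as the guide does, and performs one of the following $O(r^3)$ tests, each with probability $\Omega(r^{-3})$. Provers not involved receive a fixed question.

- **Test $(j,s,s')$.** Choose lines $\Lambda,\Lambda'$ uniformly subject to $\Lambda(s')=\Lambda'(s)$. Send them to row prover $s$ and column prover $s'$ of level $j$. Check that their answers satisfy $f(s')=f'(s)$.
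- **Test $(s)$.** Choose a uniform line $\Lambda$ in all the variables $X$. Send row prover $s$ of each level the appropriate projection. Check (3) at $X=\Lambda(0)$, using the values of the answers at $0$.

The honest provers are deterministic and local, and they pass every test.

**Soundness.** Let $x\notin\mathcal L$, fix a non-signaling strategy, and run the following experiment level by level. When the guide chooses $i_l$, pick fresh uniform $b_l,c_l,d_l\in\mathbb F^B$ and define
$$X_l(s,s')=\mathbf 1_{i_l}+s\,b_l+s'c_l+ss'd_l .$$
At level $j$, send row prover $s$ the line $X(s,\cdot)$ and column prover $s'$ the line $X(\cdot,s')$, both restricted to $X_1,\dots,X_{j'}$, together with $\rho_j$.

Let $f_{j,s}$ be the answer of row prover $s$. Let $F^j$ be the vector of polynomials of degree less than $R$ with $F^j(s)=f_{j,s}(0)$ for $s\in[R]$. For $j\le r+1$, give the guide the answer $F^j(0)$, with non-Boolean entries replaced by $0$.

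Fix $s,s'\in[R]$. Whatever $i_l$ is, the points $X_l(s,0)$, $X_l(0,s')$ and $X_l(s,s')$ are uniform and independent, and they determine $b_l,c_l,d_l$. So we may choose these three points at the very start. They determine row $s$ and column $s'$. By Lemma 3.2(1), each test has the same failure probability in the experiment as when the verifier performs it.

Suppose that all tests pass in the experiment. Then $f_{j,s}(0)$ is a linear combination of $f_{j,s}(1),\dots,f_{j,s}(R)$, with coefficients independent of $s$. These values are the column answers evaluated at $s$. Hence $F^j$ has degree at most $2r$.

Substitute $X(s,0)$ and the $F^j(s)$ into (3). Both sides have degree at most $4r$ in $s$, and they agree at $R$ points. So they agree at $s=0$, where $X$ is valid and $Z$ vanishes. Thus $E_\rho=0$ holds for the answers given to the guide. By Lemma 5.2(1), one of these answers is lucky.

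On the other hand, fix the choices $i_1,\dots,i_r$. The questions at level $j$ then depend on $\rho$ only through $\rho_j$. By Lemmas 5.2(2) and 3.2(2), a lucky answer occurs in the experiment with probability at most $B^r(r+1)\xi\le\frac12$. So the failure probabilities of the tests sum to at least $\frac12$, and the verifier rejects with probability $\Omega(r^{-3})$. The number of provers is $2R(r+2)=O(r^2)$.

Finally, run $O(r^3t)$ independent copies on disjoint sets of provers, and accept if all copies accept. Conditioned on the transcripts of the earlier copies, the provers of the next copy still follow a non-signaling strategy. The soundness errors therefore multiply, giving soundness $2^{-t}$. ∎
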